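\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
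\numberwithin{equation}{section}

\begin{document}

\title[Prescribed fundamental group and Kuranishi space]{Compact complex threefolds with prescribed fundamental group and Kuranishi space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a finitely presented group and a singularity defined over the algebraic numbers, we construct a compact complex threefold with that fundamental group whose Kuranishi space is exactly that singularity. In particular, every finitely presented group is the fundamental group of an infinitesimally rigid threefold, and also of a rigid threefold which is not infinitesimally rigid.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Morrow and Kodaira \cite[p.~45]{MK} asked for a rigid compact complex manifold $X$ with $H^1(X,\Theta_X)\neq 0$, that is, for a manifold whose Kuranishi space $\Def(X)$ is a non reduced point. Bauer and Pignatelli \cite{BP} found such manifolds in all dimensions at least two. Their examples are certain product-quotient surfaces and products of these with rigid manifolds. Behind the question of Morrow and Kodaira lies a wider one.

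\begin{problem*}
How special are rigid compact complex manifolds? More generally, which germs are Kuranishi spaces, and does the Kuranishi space restrict the fundamental group?
\end{problem*}

In low dimension rigidity is a strong condition. The projective line is the only rigid curve, and Bauer and Catanese \cite{BC} proved that a rigid projective surface is Del Pezzo or minimal of general type. In the opposite direction there are two well known universality theorems.

\begin{theorem*}[Taubes \cite{Taubes}]
Every finitely presented group is the fundamental group of a compact complex threefold.
\end{theorem*}

\begin{theorem*}[Vakil \cite{Vakil}]
Up to smooth factors, every singularity of finite type over $\ZZ$ is the deformation space of a smooth projective surface.
\end{theorem*}

Neither theorem produces rigid manifolds. The threefolds of Taubes are twistor spaces of connected sums with many projective planes, and the Riemann--Roch lower bound for their number of moduli grows with the number of summands. The smooth factors in the second theorem erase the distinction between rigid and non rigid manifolds, and Vakil asks whether they can be removed.

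Our first main result prescribes the group and the singularity at the same time, with no smooth factor. We say that a germ of complex space is \emph{defined over $\Qb$} if it is cut out in some $(\CC^N,0)$ by polynomials with algebraic coefficients. It need not be reduced.

\begin{theorem*}
Let $G$ be a finitely presented group and let $Z$ be a germ defined over $\Qb$. Then there is a compact complex threefold $Y$ with
\[
\pi_1(Y)\cong G,\qquad H^0(Y,\Theta_Y)=0,\qquad \Def(Y)\cong Z.
\]
The same holds in every dimension $n\geq 5$.
\end{theorem*}

Taking $Z$ of dimension zero, we see that from dimension three on rigidity need not restrict the fundamental group at all.

\begin{corollary*}
Every finitely presented group is the fundamental group of an infinitesimally rigid compact complex threefold. It is also the fundamental group of a rigid threefold whose Kuranishi space is any given non reduced point defined over $\Qb$.
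\end{corollary*}

The manifold $Y$ is an iterated blow-up of a threefold of the kind used by Panov and Petrunin \cite{PP} in their proof of the theorem of Taubes. The singularity comes from a configuration of points and lines in an exceptional plane. The use of such configurations goes back to \cite{Vakil}; B\"ohning, Graf von Bothmer and Pignatelli \cite{BBP} applied it to the problem of Morrow and Kodaira.

The new difficulty is to remove all the other deformations. For most groups the threefold is not even K\"ahler, so there is no projective embedding to hold it in place. We use instead rational curves with normal bundle $\hol(1)^{\oplus 2}$, the \emph{quasi-lines} of \cite{BBI}. Such a curve is locally determined by a point and a tangent direction. Blow-ups can force the direction to have constant coordinates in a frame, and they can force two such curves to meet. We show that finitely many conditions of this kind freeze the complex structure. The conditions are curved analogues of the epipolar constraints of computer vision \cite{HZ}, from which we borrow the word \emph{camera}.

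The method also applies to threefolds which carry no algebraic data. This gives our second main result.

\begin{theorem*}
Let $X$ be a compact complex threefold with a quasi-line through each point, for instance a twistor space, and assume that $\Def(X)$ is reduced. Then $X$ has arbitrarily small deformations $X_t$ such that every germ defined over $\Qb$ is the Kuranishi space of an iterated blow-up of $X_t$.
\end{theorem*}

All our examples are uniruled. We obtain nothing new about surfaces, and we do not treat dimension four. Some hypothesis on the germ is necessary, see Remark \ref{countable}.

Section \ref{sec:marked} translates incidence problems in a threefold into deformation problems for its blow-ups. Section \ref{sec:criterion} contains the criterion by which we recognize trivial deformations. In Section \ref{sec:prescribe} we show how to remove smooth factors and how to insert a given singularity. The first theorem is proved for threefolds in Section \ref{sec:groups}. The last section deals with twistor spaces and with higher dimensions.

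\section{Marked threefolds and their blow-ups}\label{sec:marked}

We begin by describing a class of deformation problems, each equivalent to the deformation problem of a compact threefold.

Manifolds are connected, $A$ denotes an Artinian local $\CC$-algebra with residue field $\CC$, and $\CC[\eps]$ is the ring of dual numbers. The completed local ring of $\Def(X)$ is a hull for the functor of deformations of $X$ over such algebras. Germs with isomorphic completed local rings are isomorphic \cite{Artin}. So, if this functor is prorepresented by the completion of a germ $S$, then $\Def(X)\cong S$.

The first part of the next lemma is classical, see \cite{Kodaira}, \cite{Horikawa}.

\begin{lemma}\label{blowup}
Let $b\colon\tilde X\to X$ be the blow-up of a compact complex manifold along a disjoint union $W$ of compact submanifolds of codimension at least two.
\begin{enumerate}
\item Blowing up is an equivalence between deformations over $A$ of the pair $(X,W)$ and deformations over $A$ of $\tilde X$.
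\item Let $W$ be a point $x$ of a smooth compact curve $C$, and fix a deformation $(X_A,x_A)$. Then deformations of the strict transform $\tilde C$ in $\tilde X_A$ correspond bijectively to deformations of $C$ in $X_A$ containing $x_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cokernel $Q$ of $\Theta_{\tilde X}\to b^*\Theta_X$ is the universal quotient bundle on the exceptional divisor, so $Rb_*Q=N_{W}$. Hence $Rb_*\Theta_{\tilde X}$ is the sheaf of vector fields tangent to $W$. Blowing up therefore induces isomorphisms on infinitesimal automorphisms, tangent spaces and obstruction spaces, which gives (1).

A deformation $\tilde C_A$ embeds in $X_A$, because its closed fibre embeds in $X$. It meets the exceptional divisor transversally in a section, and this section maps to $x_A$. Taking the strict transform is the inverse operation.
\end{proof}

A \emph{configuration} in a projective plane is a finite set of points and a finite set of lines, such that any two of the lines meet in one of the points. A deformation of a configuration is a deformation of the points and lines which preserves all incidences. We use the following form of the universality theorem of Mn\"ev and Sturmfels.

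\begin{theorem}[Lee--Vakil \cite{LV}]\label{mnev}
Let $Z$ be a germ defined over $\Qb$. There is a configuration in $\PP^2_\CC$, containing four points in general position and at least three points on each of its lines, whose space of deformations is isomorphic to $Z\times(\CC^e,0)$ for some $e$.
\end{theorem}

Indeed, by \cite[Theorem 1.3 and \S 2.1]{LV}, each point of a scheme of finite type over $\ZZ$ is in the image of a smooth morphism from an open subset of an incidence scheme. The germ $Z$ is the germ of such a scheme at a complex point. In \cite{LV} four of the points are kept fixed; letting them move adds a factor $\PGL_3$.

We also need a version of the constructions of von Staudt.

\begin{lemma}\label{staudt}
Every finite subset of $\PP^2(\Qb)$ is contained in a configuration, with each point on one of its lines, such that every deformation of the configuration over $A$ is induced by a unique element of $\PGL_3(A)$.
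\end{lemma}

\begin{proof}
Use affine coordinates $x,y$. Start with $(0,0)$, $(1,1)$ and the points at infinity of the two axes. After applying a unique element of $\PGL_3(A)$ we may assume that these four points stay fixed. Write $V_a=\{x=a\}$ and $H_a=\{y=a\}$. Joining the four points gives the line at infinity, the diagonal, and $V_0,V_1,H_0,H_1$. We have three constructions.
\begin{itemize}
\item The lines $V_a$ and $H_a$ determine each other through the point $(a,a)$ of the diagonal.
\item The parallel through $(a,b)$ to the line joining $(1,0)$ and $(0,1)$ meets $H_0$ in $(a+b,0)$.
\item The line joining $(0,0)$ and $(1,b)$ meets $V_a$ in $(a,ab)$.
\end{itemize}
For all values of $a$ and $b$, each step joins two distinct points or intersects two distinct lines. So the constructions remain valid over $A$: if they are part of the configuration, and $V_a,V_b$ deform to $V_{a'},V_{b'}$, then $V_{a+b},V_{ab}$ deform to $V_{a'+b'},V_{a'b'}$.

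Let $\beta\in\Qb$, and write its minimal polynomial over $\ZZ$ as $f=f_+-f_-$, where $f_\pm$ have nonnegative coefficients. Include $V_\beta$ and the constructions of $V_{f_+(\beta)}$ and $V_{f_-(\beta)}$. These last two are the same line. Hence, if $V_\beta$ deforms to $V_{\beta'}$, then $f(\beta')=0$. As $\beta$ is a simple root, $\beta'=\beta$, and everything used in the construction stays fixed.

Do this for the coordinates of the given affine points and for the slopes of the given points at infinity. The given points are then obtained by further joins and intersections. Finally, add all intersection points of the lines.
\end{proof}

For a point $x$ of a threefold, $\PP(T_x)$ denotes the plane of tangent directions at $x$. A \emph{frame} at $x$ is an isomorphism $\PP^2\to\PP(T_x)$.

\begin{definition}\label{marking}
A \emph{marking} $\fM$ of a compact complex threefold $X$ consists of finitely many points and finitely many smooth compact curves, such that two marked curves meet only at marked points, and with distinct tangents. In addition, a marked point $x$ may carry one of the following:
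\begin{enumerate}
\item a frame, in which the tangent directions of the marked curves through $x$ have algebraic coordinates;
\item a configuration in $\PP(T_x)$ whose points include these tangent directions, and whose other points each lie on one of its lines.
\end{enumerate}
A \emph{deformation} of $\fM$ is a deformation of $X$ together with deformations of the points, curves, frames and configurations, preserving all incidences. In case (1) the tangent directions must keep their coordinates. In case (2) they must remain the corresponding points of the configuration. We write $T(\fM)$ for the space of first order deformations.
\end{definition}

\begin{proposition}\label{realize}
For every marking $\fM$ of $X$ there is a threefold $Y$, obtained from $X$ by successively blowing up points and smooth curves, whose deformations over $A$ are equivalent to those of $\fM$, functorially in $A$. In particular $T(\fM)\cong H^1(Y,\Theta_Y)$.
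\end{proposition}

\begin{proof}
By Lemma \ref{staudt} we can replace each frame by a configuration containing the tangent directions, without changing the deformation problem.

Blow up the marked points, so that the configurations lie in the exceptional planes $E_x$. Next blow up those points of the configurations which lie on one of their lines. The strict transforms of the marked curves and of the lines are now pairwise disjoint. Blow them up to obtain $Y$.

By Lemma \ref{blowup}, a deformation of $Y$ is a deformation of $X$, of the points of both stages, and of the curves and lines, in which each curve or line still passes through the centres lying on it. A line $L\subset E_x$ stays inside the deformed plane, because $\hol(E_x)$ has degree $-1$ on $L$, so that the equation of the plane vanishes on every deformation of $L$. Hence the points of the second stage stay in the plane as well. The strict transform of a marked curve passes through such a point exactly when the point is its tangent direction. These are the data of a deformation of $\fM$.
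\end{proof}

\section{A criterion for the triviality of a deformation}\label{sec:criterion}

In this section we show that a first order deformation is trivial if enough pairs of quasi-lines continue to meet.

Let $C$ be a quasi-line in a threefold $X$, that is, a smooth rational curve with $N_C\cong\hol(1)^{\oplus2}$. For every divisor $D$ of degree two on $C$ we have
\[
H^0(N_C(-D))=H^1(N_C(-D))=0.
\]
Hence, in any deformation of $X$, the curve $C$ has a unique deformation through given deformations of two of its points. It also has a unique deformation through a given deformation of a point $a\in C$ and of the tangent direction at $a$. These depend holomorphically on the data.

The strict transform of $C$ in the blow-up of $X$ at $a$ has trivial normal bundle. So it has a neighbourhood $\mathcal N$ which is a $\PP^1$-bundle over an open subset of $\PP(T_a)$. The fibres are the strict transforms of the quasi-lines through $a$ near $C$.

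\begin{remark}\label{avoid}
A finite union of points and compact curves meets only the fibres of $\mathcal N$ over a closed set of measure zero. Thus, given finitely many points and curves of $X$, the quasi-lines through $a$ near $C$ which meet them at most in $a$, and have a different tangent there, form a dense open set.
\end{remark}

\begin{definition}
A \emph{camera} $c$ consists of a point $a$ with a frame, a bundle $\mathcal N$ as above, and a nonempty open set $U_c\subset X\setminus\{a\}$ contained in $\mathcal N$. We call $a$ the \emph{centre} and $U_c$ the \emph{domain}. The images in $X$ of the fibres of $\mathcal N$ are the \emph{rays}, and $R_c(w)$ is the ray through $w\in U_c$.

A \emph{tripod} is a triple of cameras with distinct centres and the same domain, whose rays through each point of the domain have linearly independent tangents.

A point $w\in U_c\cap U_{c'}$ is \emph{good} for $c,c'$ if $R_c(w)$ and $R_{c'}(w)$ meet only at $w$, and with distinct tangents. This is an open condition.
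\end{definition}

Every point $w$ of a quasi-line lies in the domain of a tripod: take three nearby quasi-lines through $w$ with independent tangents, and a centre on each of them.

Let $X_\eps$ be a first order deformation of $X$. The sections $\Spec\CC[\eps]\to X_\eps$ through $w\in X$ form an affine space $\sA_w$ under $T_w$. These spaces form a holomorphic affine bundle $\sA$, whose class in $H^1(X,\Theta_X)$ is the Kodaira--Spencer class. A holomorphic section of $\sA$ over an open set is the same as a trivialization of $X_\eps$ over that set.

Suppose that the centre and the frame of a camera $c$ are deformed along with $X$. Then each ray has a unique deformation through the deformed centre whose tangent direction keeps its coordinates. The elements of $\sA_w$ which lie on this deformation of $R_c(w)$ form an affine line
\[
\ell_c(w)\subset\sA_w,
\]
parallel to the tangent of the ray and depending holomorphically on $w\in U_c$.

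\begin{theorem}\label{criterion}
Consider a first order deformation of $X$ and of the centres and frames of finitely many cameras.
\begin{enumerate}
\item Let $c_1,c_2,c_3$ be a tripod with domain $U$, and assume that the lines $\ell_{c_i}(w)$ are pairwise coplanar for all $w\in U$. Then they have a unique common point $\sigma(w)$, and $\sigma$ is a trivialization over $U$. Every line of $\sA_w$ which is coplanar with each of the three passes through $\sigma(w)$.
\item Assume that $\ell_c(w)$ and $\ell_{c'}(w)$ are coplanar for all cameras $c,c'$ and all $w\in U_c\cap U_{c'}$. Then the trivializations in (1) glue over the union of the domains of the tripods.
\item Let $\sigma$ be a trivialization over all of $X$, with $\sigma(w)\in\ell_c(w)$ on a nonempty open subset of $U_c$. Then the centre and the frame of $c$ are constant with respect to $\sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
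The three lines meet in pairs. They do not lie in one plane, since their directions are independent. So they are concurrent, and the common point depends holomorphically on $w$. Suppose that a line $\ell$ is coplanar with each of them and misses $\sigma(w)$. Then all three lie in the plane spanned by $\ell$ and $\sigma(w)$, which is impossible. This proves (1).

By the last assertion of (1), the point $\sigma(w)$ defined by one tripod lies on the three lines of any other tripod whose domain contains $w$. This proves (2).

In (3), use $\sigma$ to write the deformation of a ray as a section of its normal bundle. For an open set of rays this section vanishes on an open subset, hence identically. The displacement of the centre is tangent to all these rays, so it is zero. Their tangent directions are then constant and have constant coordinates, so the frame is constant.
\end{proof}

\begin{remark}\label{noaut}
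We say that a marking \emph{contains} a camera if the centre is a marked point carrying the frame of the camera. A marking which contains a tripod has no infinitesimal automorphisms. Indeed, such an automorphism preserves every ray. So it is a vector field tangent to three independent directions at each point of an open set.
\end{remark}

\section{Prescribing the Kuranishi space}\label{sec:prescribe}

We now remove smooth factors by requiring pairs of rays to meet. Only rays with algebraic direction can be marked, and we achieve this by moving the base point along the smooth factor.

\begin{lemma}\label{slice}
Let $(Z,0)$ be a germ. Let $(X_s,\fM_s)$ be a holomorphic deformation of a marked threefold over a neighbourhood $S$ of the origin in $Z\times\CC^d$. Assume that:
\begin{enumerate}
\item for every $s\in S$, the completion of $S$ at $s$ prorepresents the deformations of $\fM_s$;
\item for every nonzero tangent vector $v$ to $\{0\}\times\CC^d$ at the origin, there are cameras $c,c'$ contained in $\fM_0$ and a good point $w$ for them, such that $\ell_c(w)\cap\ell_{c'}(w)=\emptyset$ in the deformation given by $v$.
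\end{enumerate}
Then there are points $s\in\{0\}\times\CC^d$, arbitrarily near the origin, such that $\fM_s$ can be enlarged to a marking of $X_s$ whose deformations are prorepresented by the completion of $Z$.
\end{lemma}

\begin{proof}
Let $w$ be good for $c,c'$. Consider the rays of the deformed cameras in $X_s$ whose pair of directions $\alpha\in\PP^2\times\PP^2$ is near that of $R_c(w),R_{c'}(w)$. In suitable coordinates near $w$ they are graphs
\[
\{y=y_1(x),\ z=z_1(x)\},\qquad \{x=x_2(y),\ z=z_2(y)\},
\]
which reduce to the first two coordinate axes at the initial parameters. The equations $y=y_1(x)$, $x=x_2(y)$ have a unique small solution. Substituting it into $z_1-z_2$ gives a holomorphic function $g(s,\alpha)$. Over any base, the two rays have a common section near $w$ if and only if $g=0$, and this section is unique. In particular, $dg(v)=0$ if and only if $\ell_c(w)$ meets $\ell_{c'}(w)$.

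We choose triples $(c_k,c_k',w_k)$, for $k=1,\dots,d$, such that the differentials of the corresponding functions $g_k$ are independent on $\CC^d$. To choose the $k$-th, apply (2) to a nonzero vector killed by $dg_1,\dots,dg_{k-1}$. The conclusion of (2) is open in $w$. So by Remark \ref{avoid} we may assume that each of the two new rays meets the marking and the earlier rays only at its own centre, and has a new tangent direction there.

Let $\alpha^0$ be the tuple of the directions of these $2d$ rays. By the implicit function theorem, for $\alpha$ near $\alpha^0$ the subspace
\[
S_\alpha=\{g_1(\,\cdot\,,\alpha)=\dots=g_d(\,\cdot\,,\alpha)=0\}\subset S
\]
is the graph of a holomorphic map $h_\alpha$ from a neighbourhood of $0$ in $Z$ to $\CC^d$. Moreover $h_\alpha(0)\to0$ as $\alpha\to\alpha^0$.

Choose $\alpha$ with algebraic coordinates and put $s=(0,h_\alpha(0))$. Add to $\fM_s$ the $2d$ rays with directions $\alpha$ and their $d$ intersection points. If $\alpha$ is close enough to $\alpha^0$, no other intersections have appeared, and we obtain a marking. In a deformation of $\fM_s$ the new rays deform uniquely. The new points deform, again uniquely, if and only if all the $g_k$ vanish. By (1), the deformations of the enlarged marking are prorepresented by the completion of $(S_\alpha,s)\cong Z$.
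\end{proof}

\begin{theorem}\label{insert}
Let $X$ be a compact complex threefold with a marking $\fM$ which contains a tripod and satisfies $T(\fM)=0$. Then, for every germ $Z$ defined over $\Qb$, there is an iterated blow-up $Y$ of $X$ along points and smooth curves with $H^0(Y,\Theta_Y)=0$ and $\Def(Y)\cong Z$.
\end{theorem}

\begin{proof}
By Remark \ref{noaut}, every deformation of $\fM$ has a unique trivialization. Let $c_1,c_2,c_3$ be the tripod, and let $w_0$ be a point of its domain which is off the marking. By Remark \ref{avoid} there is a quasi-line $C$ through $w_0$ which is disjoint from the marking and meets each $R_{c_i}(w_0)$ only at $w_0$, with a different tangent. Fix two further distinct points $p,q\in C$.

Place the configuration of Theorem \ref{mnev} in $\PP(T_p)$. After a projective transformation, its points $y_1,\dots,y_m$ are as close as we like to the tangent direction of $C$. Let $C_j$ be the quasi-line near $C$ through $p$ with tangent direction $y_j$. These curves meet each other only at $p$ and are disjoint from $\fM$. Choose $q_j\in C_j$ near $q$, and a frame at $q_j$ in which the direction of $C_j$ is $(1:0:0)$. Adding all these data to $\fM$ gives a marking $\fM_0$.

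Let $S$ be the space of nearby choices of $p$, of the configuration in $\PP(T_p)$ with its incidences, of the points $q_j\in C_j$, and of the frames. The curves $C_j$ are determined by $p$ and the $y_j$. Hence $S$ is smooth over the space of Theorem \ref{mnev}, so that $S\cong Z\times(\CC^d,0)$ for some $d$. It satisfies condition (1) of Lemma \ref{slice}.

We check condition (2). The quasi-line joining $q_j$ to $w_0$ is near $C$. It defines a camera $c'_j$ with centre $q_j$, and all points $w$ near $w_0$ are good for each pair $c_i,c'_j$. Let $v$ be a tangent vector to $S$ such that $\ell_{c_i}(w)$ meets $\ell_{c'_j}(w)$ for all $i,j$ and all such $w$.

Let $\sigma$ be the trivialization in which $\fM$ is constant. The three lines $\ell_{c_i}(w)$ pass through $\sigma(w)$. By Theorem \ref{criterion}(1), so does $\ell_{c'_j}(w)$. By Theorem \ref{criterion}(3), the point $q_j$ and its frame are constant. Hence $C_j$ is constant, since it is determined by $q_j$ and its direction there. Then $p=C_1\cap C_2$ and the points $y_j$ are constant. So are the lines of the configuration, as each contains two of the $y_j$. Thus $v=0$.

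The underlying threefold is $X$ at all points of $S$. The theorem follows from Lemma \ref{slice}, Proposition \ref{realize} and Remark \ref{noaut}.
\end{proof}

\section{Threefolds with given fundamental group}\label{sec:groups}

Here we prove the first main result in dimension three.

\begin{theorem}\label{main}
For every finitely presented group $G$ there is a compact complex threefold $X$ with $\pi_1(X)\cong G$ and with the following property. Every germ $Z$ defined over $\Qb$ is isomorphic to $\Def(Y)$ for some iterated blow-up $Y$ of $X$ along points and smooth curves, with $H^0(Y,\Theta_Y)=0$.
\end{theorem}

Such blow-ups preserve the fundamental group, so this implies the statement in the introduction. The group is supplied by the following theorem.

\begin{theorem}[Panov--Petrunin \cite{PP}]\label{telescopic}
Let $G$ be a finitely presented group. The group generated by the reflections in the faces of the right-angled $120$-cell in hyperbolic space $\HH^4$ has an orientation preserving subgroup $\Gamma$ of finite index such that the topological space $\HH^4/\Gamma$ has fundamental group $G$.
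\end{theorem}

As in \cite{PP} and \cite{FP}, we pass to the twistor space of $\HH^4$. This is the domain
\[
\Omega=\{|z_0|^2+|z_1|^2>|z_2|^2+|z_3|^2\}\subset\PP^3 .
\]
The fibres of the projection $\Omega\to\HH^4$ are projective lines, called twistor lines. The group $\Gamma$ acts properly and cocompactly on $\Omega$ through $\mathrm{PSp}(1,1)\subset\PGL_4(\CC)$. The Gram matrix of the $120$-cell has algebraic entries, so we may assume that $\Gamma\subset\PGL_4(\Qb)$.

The stabilizer of a point of $\HH^4$ is a group of diagonal matrices in $\mathrm{SO}(4)$. The element $-1$ acts trivially on the twistor line and by $-1$ on its normal bundle. An element with two eigenvalues $-1$ acts as a half turn on the twistor line, and with eigenvalues $1,-1$ on the normal space at each fixed point. So every nontrivial element fixing a point of $\Omega$ is an involution with tangent eigenvalues $1,-1,-1$. Its fixed locus in $\PP^3$ is a pair of lines. Let $F\subset\Omega$ be the set of points with nontrivial stabilizer.

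The singularities of $\Omega/\Gamma$ are therefore of two types: the product of a line and a surface node, and $\{t^2=abc\}$. Let $X$ be the blow-up of $\Omega/\Gamma$ along its reduced singular locus, and let $E$ be the exceptional divisor.

For the first type, choose affine coordinates on $\PP^3$, defined over $\Qb$, in which the involution is $(x,y,z)\mapsto(x,-y,-z)$. One of the two charts of $X$ has coordinates
\begin{equation}\label{chart}
(x,u,r)=(x,\,y^2,\,z/y),\qquad E=\{u=0\}.
\end{equation}
For the second type, the ideal blown up is $(t,ab,bc,ca)$. The charts have coordinates $(ab/t,bc/t,ca/t)$ and, up to permutation, $(a,b,t/ab)$.

Thus $X$ is smooth, and every component of $E$ dominates a singular curve. The fibres of $X\to\Omega/\Gamma$ are points or trees of rational curves, and those of $\Omega/\Gamma\to\HH^4/\Gamma$ are spheres. All of them are simply connected, so $\pi_1(X)\cong G$.

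We have $X\setminus E=(\Omega\setminus F)/\Gamma$. A point of $X\setminus E$, a frame, or the image of a line is called \emph{algebraic} if it comes from an object of $\PP^3$ defined over $\Qb$.

\begin{lemma}\label{lines}
\leavevmode
\begin{enumerate}
\item Through every point of $X\setminus E$ passes a quasi-line contained in $X\setminus E$ which is the image of a line of $\Omega$.
\item For every component $E_i$ of $E$ there are coordinates as in \eqref{chart} and a nonempty open set $\Lambda_i$ of triples $(x_0,\lambda,r_0)$, with $\lambda\neq0$, with the following property. The line $s\mapsto(x_0+s,\lambda s,\lambda r_0s)$ lies in $\Omega$, and it gives a smooth rational curve $R\subset X$ which meets $E$ only at $s=0$, in a point of $E_i$. Near that point $R$ is given by
\begin{equation}\label{parabola}
(x,u,r)=(x_0+s,\ \lambda^2s^2,\ r_0).
\end{equation}
\end{enumerate}
\end{lemma}

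\begin{proof}
Let $q\in\Omega$, and let $L$ be a general line through $q$ close to the twistor line through $q$. Then $L\subset\Omega$ and $L\cap F\subset\{q\}$.

Suppose that $\gamma\neq1$ and that $\gamma L$ meets $L$. By properness $\gamma$ preserves the twistor line, so $\gamma$ is an involution. It does not preserve $L$, since $L$ would then contain two points of $F$. So $L\cap\gamma L$ is a single point fixed by $\gamma$, which must be $q$. Hence $L\to\Omega/\Gamma$ is injective.

If $q\notin F$, this proves (1), because the quotient map is a local isomorphism along $L$. For (2), take $q$ over a general point of the image of $E_i$. Formula \eqref{parabola} follows from \eqref{chart}, and it shows that the lift of $L$ to $X$ is an immersion at $q$ as well. The conditions imposed on $q$ and $L$ are open in $(x_0,\lambda,r_0)$.
\end{proof}

By Theorem \ref{insert}, the next proposition completes the proof of Theorem \ref{main}.

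\begin{proposition}\label{rigidmarking}
The threefold $X$ has a marking $\fM$ which contains a tripod and satisfies $T(\fM)=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the cameras.} Consider the universal extension
\[
0\to\Theta_X\to\sE\to H^1(X,\Theta_X)\otimes\hol_X\to0 .
\]
The affine bundle $\sA$ of a first order deformation is isomorphic to the preimage in $\sE$ of its Kodaira--Spencer class.

If a connected open set $V$ contains a quasi-line $C$, then $H^0(V,\sE)$ is finite dimensional, because $\sE|_C\otimes\operatorname{Sym}^kN_C^\vee$ has no sections for large $k$. Exhaust $X\setminus E$ by an increasing sequence of such sets $V_k$, relatively compact in $X\setminus E$. The restriction maps between the spaces $H^0(V_k,\sE)$ are injective, hence bijective for large $k$. Fix $k$ so large that every section of $\sE$ over $V_k$ extends to $X\setminus E$. After enlarging $k$ and shrinking the sets $\Lambda_i$, we may also assume that $V_k$ meets all the curves $R$ of Lemma \ref{lines}(2).

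By Lemma \ref{lines}(1), the closure of $V_k$ is covered by the domains of finitely many tripods whose rays are images of lines in $\Omega\setminus F$. We take the domains connected and meeting $V_k$, so that their union $V$ is connected. After a small perturbation, the centres are distinct and the centres and frames are algebraic. By the choice of $k$, every trivialization over $V$ of a first order deformation of $X$ extends to $X\setminus E$.

\emph{Step 2: choice of the marking.} Call a marking \emph{admissible} if it consists of:
\begin{itemize}
\item the centres and frames of these cameras;
\item finitely many of their algebraic rays;
\item finitely many algebraic curves $R$ as in Lemma \ref{lines}(2), meeting $E$ at distinct points;
\item all intersection points of the marked curves.
\end{itemize}
We require in addition that each marked $R$ contain a finite set $D$ of points, each lying on two marked rays, with $H^0(N_R(-D))=0$. This can always be achieved by adding two rays through each of sufficiently many algebraic points of $R\cap V$.

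These data do form markings. Indeed, two images of lines which are tangent at a point of $X\setminus E$ coincide, and all tangent directions at the centres are algebraic.

A deformation of $X$ and of the framed centres extends in at most one way to an admissible marking. It determines first the rays, then their intersection points, then the curves $R$, and finally the remaining points. Hence $T(\fM')\to T(\fM)$ is injective whenever $\fM\subset\fM'$ are admissible.

Choose an admissible $\fM$ with $\dim T(\fM)$ minimal, and let $v\in T(\fM)$. Then $v$ extends to every larger admissible marking. We show that $v=0$.

\emph{Step 3: $v$ is trivial outside $E$.} Let $w$ be an algebraic point in the domains of two cameras $c,c'$. If the two rays through $w$ coincide, the lines $\ell_c(w),\ell_{c'}(w)$ are parallel. Otherwise we can add both rays and the point $w$ to $\fM$, so the two lines meet. In both cases they are coplanar. Algebraic points are dense, so the lines are coplanar for all $w\in U_c\cap U_{c'}$.

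Theorem \ref{criterion}(2) gives a trivialization $\sigma$ over $V$. By Step 1 it extends to $X\setminus E$.

\emph{Step 4: $\sigma$ extends across $E$.} Let $R$ be an algebraic curve with parameter in $\Lambda_i$ whose point on $E$ is off the marking. The parameters of these curves are dense in $\Lambda_i$. We can add $R$ to the marking, so it has a deformation $R_\eps$ in $X_\eps$. For any algebraic $w\in R\cap V$ we can add, in addition, two rays of a tripod through $w$. It follows that $R_\eps$ contains $\sigma(w)$. By density and the identity theorem, $R_\eps$ contains $\sigma(w)$ for all $w\in R\setminus E$.

Near $R\cap E$, subtract from $\sigma$ a local holomorphic section of $\sA$. We get a vector field
\[
\xi=\xi_x\partial_x+\xi_u\partial_u+\xi_r\partial_r,
\]
holomorphic for $u\neq0$. Since $R_\eps$ is defined along all of $R$, the image of $\xi$ in $N_R$ extends holomorphically across $s=0$. By \eqref{parabola}, this says that the functions
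\begin{equation}\label{normal}
\xi_r\qquad\text{and}\qquad \xi_u-2\lambda^2s\,\xi_x,
\end{equation}
restricted to $R$, are holomorphic at $s=0$. Their Laurent coefficients in $s$ depend continuously on $(x_0,\lambda,r_0)$. So the negative ones vanish for all nearby parameters.

Now fix $\lambda$. Then $(x_0,s,r_0)$ are local coordinates on the double cover $u=\lambda^2s^2$, and the functions \eqref{normal} are holomorphic on this cover. Pass to the coordinates $(x,s,r)$, in which the covering involution is $s\mapsto-s$ and the functions $\xi_x,\xi_u,\xi_r$ are even. Separating even and odd parts, we find that $\xi_r$, $\xi_u$ and $s\xi_x$ are holomorphic. Since $s\xi_x$ is odd, $\xi_x$ is holomorphic too.

Thus $\sigma$ extends across a nonempty open subset of every component of $E$. By the identity theorem for Laurent coefficients it extends across all smooth points of $E$, and by Hartogs' theorem to all of $X$.

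By Theorem \ref{criterion}(3), the centres and frames are constant with respect to $\sigma$. By the uniqueness in Step 2, so is the whole marking. Hence $v=0$.
\end{proof}

\section{Twistor spaces and higher dimensions}\label{sec:last}

We turn to the second main result. The fibres of a twistor space are quasi-lines \cite{AHS}, so it applies, for example, to the unobstructed twistor spaces of \cite{DF} and to twistor spaces of K3 surfaces \cite{BKS}.

\begin{theorem}\label{twistor}
Let $X$ be a compact complex threefold with a quasi-line through each point, and assume that $\Def(X)$ is reduced. Then there are points $t\in\Def(X)$, arbitrarily near the origin, such that every germ defined over $\Qb$ is the Kuranishi space of an iterated blow-up of $X_t$ along points and smooth curves.
\end{theorem}

\begin{proof}
By compactness, small deformations of $X$ again have a quasi-line through each point. The smooth points of $\Def(X)$ are dense, and the Kuranishi family is complete at nearby points \cite{Kuranishi}. So we may assume that $\Def(X)$ is smooth.

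Cover $X$ by the domains of finitely many tripods. After shrinking the domains slightly, we may move the centres freely in small open sets. We claim that they can be chosen distinct, and such that the good points are dense in $U_c\cap U_{c'}$ for all $c\neq c'$.

Choose the centres one at a time. Fix an earlier camera $c$ and a point $w\in U_c\cap U_{c'}$. The map sending the centre of $c'$ to the direction of $R_{c'}(w)$ at $w$ is a submersion. By Remark \ref{avoid}, applied at $w$, the centres for which $w$ is good form a dense open set. Baire's theorem, applied to a countable dense set of points $w$, proves the claim.

Let $\fM_0$ consist of the framed centres. The space of framed points in the fibres of the Kuranishi family is smooth, and its tangent space maps onto $T(\fM_0)$. Choose a submanifold $S$ through the base point whose tangent space maps isomorphically onto $T(\fM_0)$.

The blow-ups of Proposition \ref{realize} form a family over $S$ with bijective Kodaira--Spencer map. By Remark \ref{noaut} its fibres have no vector fields. Hence the Kodaira--Spencer map is injective at nearby points, and by semicontinuity of $h^1(\Theta)$ it is bijective there. So $S$ satisfies condition (1) of Lemma \ref{slice}, with $Z$ a reduced point.

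Let $v$ be a nonzero tangent vector to $S$. By Theorem \ref{criterion}(2) and (3), there are cameras $c,c'$ whose lines $\ell_c(w),\ell_{c'}(w)$ are skew at some point $w$. They are then skew on an open set, which contains good points. This is condition (2).

Lemma \ref{slice} now gives arbitrarily small deformations $X_t$ with a marking $\fM$ which contains a tripod and satisfies $T(\fM)=0$. We conclude by Theorem \ref{insert}.
\end{proof}

Examples of higher dimension are obtained by taking products, as in \cite{BP}.

\begin{corollary}\label{higher}
Let $n\geq5$, let $G$ be a finitely presented group, and let $Z$ be a germ defined over $\Qb$. There is a compact complex manifold of dimension $n$, without nonzero holomorphic vector fields, with fundamental group $G$ and Kuranishi space $Z$.
\end{corollary}

\begin{proof}
Let $Y$ be as in Theorem \ref{main}. Let $W$ be the blow-up of $\PP^{n-3}$ at $n-1$ points in general position. It is simply connected, and $H^0(\Theta_W)=H^1(\Theta_W)=0$ by Lemma \ref{blowup}. By \cite[Lemma 5.2]{BP}, we have $\Def(Y\times W)=\Def(Y)\times\Def(W)$ whenever
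\[
h^0(\Theta_Y)\,h^1(\hol_W)=h^0(\Theta_W)\,h^1(\hol_Y)=0 .
\]
This holds here, so $Y\times W$ has the required properties.
\end{proof}

\begin{remark}\label{countable}
The hypothesis that $Z$ is defined over $\Qb$ cannot simply be dropped, even for $Z$ of dimension zero.

There are countably many closed smooth manifolds, and the complex structures on each form a separable metrizable space. By \cite{Kuranishi}, every complex structure close to a given one is isomorphic to a fibre of its Kuranishi family. So the isomorphism class of a structure with zero dimensional Kuranishi space is open, and there are only countably many such classes. On the other hand, the algebras
\[
\CC[x,y]\big/\big((x,y)^5,\ xy(x-y)(x-\mu y)\big),\qquad \mu\in\CC\setminus\{0,1\},
\]
fall into uncountably many isomorphism classes.
\end{remark}

\end{document}
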